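# Conjugacy separability and virtual retractions for arithmetic complex hyperbolic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every torsion-free cocompact congruence lattice of simplest type in $\mathrm{PU}(n,1)$ is conjugacy separable. This establishes, for these groups, Zalesskii's conjecture that arithmetic groups without the congruence subgroup property are conjugacy separable. We also prove that in every lattice of simplest type, loxodromic elements with distinct axes have powers that are linearly independent in the homology of a finite-index subgroup. In particular, every cocompact lattice of simplest type virtually retracts onto each of its cyclic subgroups. For $n\ge2$ these groups are not cubulable. The proofs use an asymptotic orthogonality theorem for periods of theta series along closed geodesics.

## 1. Introduction

An element $\alpha$ of a group $\Gamma$ is *conjugacy distinguished* if every element not conjugate to $\alpha$ remains non-conjugate to it in some finite quotient. The group is *conjugacy separable* if all its elements are conjugacy distinguished.

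For semisimple arithmetic groups, the congruence subgroup property obstructs conjugacy separability. Zalesskii conjectured in 2013 that arithmetic groups without this property are conjugacy separable (see [CRZ]). Two families of arithmetic lattices in simple Lie groups are known to fail the congruence subgroup property: most real hyperbolic lattices, and the complex hyperbolic lattices of simplest type [Ka, Sh].

### Previous results

Minasyan and Zalesskii [MZ] proved that virtually compact special hyperbolic groups are conjugacy separable. By [Ag, BHW], this covers cocompact lattices in $\mathrm{SO}(3,1)$ and cocompact standard arithmetic lattices in $\mathrm{SO}(n,1)$. Chagas, del Río and Zalesskii [CRZ] extended the result to all standard arithmetic lattices in $\mathrm{SO}(n,1)$. These groups also virtually retract onto their cyclic subgroups, a property introduced by Long and Reid [LR].

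All these results rely on special cube complexes. They cannot apply to cocompact lattices in $\mathrm{PU}(n,1)$ with $n\ge2$, which are not cubulable (see [DP]).

Much less is known about non-congruence quotients of complex hyperbolic lattices. For lattices of simplest type, the main results are:

- positive virtual first Betti number [Ka, Sh];
- residual finiteness of certain central extensions [ST, Hi];
- nonvanishing of the cohomology of the profinite completion [St];
- an example of a RFRS lattice in $\mathrm{PU}(2,1)$ [AS], which gives virtual cyclic retractions in its commensurability class.

To my knowledge, no lattice in $\mathrm{PU}(n,1)$ with $n\ge2$ was previously known to be conjugacy separable.

### New results

Let $F$ be a totally real number field and $E$ a totally imaginary quadratic extension. Let $(V,h)$ be a hermitian space over $E$ of dimension $n+1\geq 2$, of signature $(n,1)$ at one real place of $F$ and definite at the others. Put $G=\mathrm{SU}(V,h)$.

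A lattice in $\mathrm{PU}(n,1)$ is *of simplest type* if it is commensurable with the image of an arithmetic subgroup of such a group $G(F)$. It is a *congruence lattice* if it contains the image of a congruence subgroup of $G(F)$. These lattices are cocompact whenever $F\ne\mathbb Q$. All non-uniform arithmetic lattices, such as the Picard modular groups, are of simplest type.

**Theorem A.** *Let $\Gamma<\mathrm{PU}(n,1)$ be a congruence lattice of simplest type. Every loxodromic element of $\Gamma$ is conjugacy distinguished. In particular, if $\Gamma$ is torsion-free and cocompact, then $\Gamma$ is conjugacy separable.*

*More precisely, if $\alpha$ is loxodromic and $\alpha'$ is not conjugate to $\alpha$, then they are non-conjugate in $\Gamma/[\Delta',\Delta']$ for some normal congruence subgroup $\Delta'$.*

The next two results need no congruence hypothesis.

**Theorem B.** *Let $\Gamma<\mathrm{PU}(n,1)$ be any lattice of simplest type, and let $\alpha_1,\dots,\alpha_k\in\Gamma$ be loxodromic with pairwise distinct axes. There are a congruence subgroup $\Delta'$ and an integer $m\ge1$ such that $\alpha_1^m,\dots,\alpha_k^m$ lie in $\Gamma\cap\Delta'$ and are linearly independent in $H_1(\Gamma\cap\Delta';\mathbb Q)$.*

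Thus every closed geodesic on a complex hyperbolic manifold of simplest type is covered by a rationally non-null-homologous closed geodesic in some finite cover.

**Corollary C.** *In a cocompact lattice of simplest type in $\mathrm{PU}(n,1)$, every cyclic subgroup is a retract of a subgroup of finite index.*

Theorem A does not treat elliptic elements, parabolic elements or non-congruence lattices. We therefore do not prove Zalesskii's conjecture in full.

### Method

Following Kazhdan [Ka], we use the Weil representation to construct a homomorphism from the congruence subgroup of level $N$ to a finite-dimensional Hilbert space (§2). Our main technical result, Theorem 5.1, says that along a suitable sequence of levels the images of distinct closed geodesics become orthogonal, with squared norms asymptotic to $2\pi$ times their lengths.

There are two ingredients. First, a matrix coefficient of the finite Weil representation is small unless the group element is congruent modulo $N$ to a rational matrix of small height (§3). Second, the levels can be chosen so that a cyclic group contains very few such elements (§4).

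The use of moduli at which units have small order is inspired by Rohrlich [Ro], and the sieve argument in §4 is due to Erdős [Er]. Summing a wave packet over a short period is familiar from quantum cat maps [FND].

## 2. Theta cocycles

Choose $0\ne\iota\in E$ with $\bar\iota=-\iota$. Then
$$\langle u,v\rangle=\mathrm{Tr}_{E/\mathbb Q}(\iota h(u,v))$$
is a symplectic form on the $\mathbb Q$-space $V$, which has dimension $2g$ with $g=(n+1)[F:\mathbb Q]\ge2$. Fix a symplectic basis, and let $L=\mathbb Z^{2g}$ be its integral span. We obtain embeddings
$$G(F)\subset \mathrm{Sp}_{2g}(\mathbb Q),\qquad G_\infty:=G(F\otimes\mathbb R)=\mathrm{SU}(n,1)\times\mathrm{SU}(n+1)^{[F:\mathbb Q]-1}\subset\mathrm{Sp}_{2g}(\mathbb R).$$

Let $\mathcal S\subset L^2(\mathbb R^g)$ be the Schwartz space. For $v=(p,q)\in\mathbb R^{2g}$ put
$$\rho(v)f(\xi)=e^{\pi i p\cdot q+2\pi i q\cdot \xi}f(\xi+p).$$
These operators act irreducibly and satisfy $\rho(u)\rho(v)=e^{\pi i\langle u,v\rangle}\rho(u+v)$. For $f,f'\in\mathcal S$, the function $v\mapsto(\rho(v)f,f')$ is Schwartz. See [Fol] for these facts and for the Fock model used below.

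We use two classical theorems.

**(W)** *There is a unitary representation $\omega$ of $G_\infty$ on $L^2(\mathbb R^g)$, preserving $\mathcal S$, such that $\omega(\gamma)\rho(v)\omega(\gamma)^{-1}=\rho(\gamma v)$. The functional $\Theta(f)=\sum_{k\in\mathbb Z^g}f(k)$ is fixed by a congruence subgroup of $G(F)$.*

This follows from Weil's invariance of the adelic theta distribution, together with the splitting of the adelic metaplectic cover over a unitary group compatibly with rational points. See [Ka], [BW, Ch. VIII] and [GR, Prop. 3.1.1].

**(M)** (Mennicke [Me]) *For $g\geq2$, the kernel of $\mathrm{Sp}_{2g}(\mathbb Z)\to\mathrm{Sp}_{2g}(\mathbb Z/N)$ is generated by the transvections $u\mapsto u+N\langle u,v\rangle v$, with $v\in L$.*

Fix any torsion-free congruence subgroup $\Delta\subset G(F)\cap \mathrm{Sp}_{2g}(\mathbb Z)$ that fixes $\Theta$. We identify it with its image in $\mathrm{PU}(n,1)$. Let $\Delta(N)$ be the kernel of reduction modulo $N$ on $\Delta$, and let $\overline\Delta$ be the closure of $\Delta$ in $\mathrm{Sp}_{2g}(\widehat{\mathbb Z})$.

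A rational matrix in $\overline\Delta$ is integral and satisfies the equations defining $G$. Since $\Delta$ is a congruence subgroup, it follows that
$$\overline\Delta\cap M_{2g}(\mathbb Q)=\Delta. \tag{1}$$

Normalize the metric on the ball $\mathbb B^n$ by $d(0,z)=\operatorname{artanh}|z|$. Write $\tau(\gamma)$ for the translation length of $\gamma$. The following cocycle is classical, but we need its exact norm.

**Lemma 2.1.** *There is a map $b:G_\infty\to\mathcal S$ such that*
$$b(\gamma\gamma')=b(\gamma)+\omega(\gamma)b(\gamma'),\qquad \|b(\gamma)\|^2=2\pi\log\cosh d(0,\gamma0).$$

*Proof.* Choose a suitable complex embedding of $E$ above each real place of $F$. We get complex coordinates $v_0,\dots,v_{g-1}$ on $V\otimes\mathbb R$ in which
$$\langle u,v\rangle=\operatorname{Im}\Big(-u_0\bar v_0+\sum_{j\ge1}u_j\bar v_j\Big).$$
The group $\mathrm{SU}(n,1)$ acts in the standard way on $(v_0,v')$, where $v'=(v_1,\dots,v_n)$. The ball coordinate is $z=v'/v_0$.

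By the Stone–von Neumann theorem we may work in the Fock space of entire functions of $w_0,\dots,w_{g-1}$ with weight $e^{-\pi|w|^2}$, where
$$d\rho(v)=\pi\bar v_0w_0-v_0\partial_0+\sum_{j\ge1}(\pi v_jw_j-\bar v_j\partial_j).$$
Here $\mathcal S$ consists of the functions whose homogeneous components have rapidly decreasing norms. The Lie algebra of $G_\infty$ is perfect, so $d\omega$ is the restriction of the usual infinitesimal metaplectic representation. That is, $d\omega(X)$ is the symmetrized quadratic expression in the $w_j,\partial_j$ that satisfies $[d\omega(X),d\rho(v)]=d\rho(Xv)$.

For $c\in\mathbb C^n$, define $X_c\in\mathfrak{su}(n,1)$ by $X_c(v_0,v')=(\bar c\cdot v',\,v_0c)$. Its vector field on the ball is $\dot z=c-(\bar c\cdot z)z$. Computing the commutators gives
$$d\omega(X_c)=\pi w_0(c\cdot w')-\pi^{-1}\partial_0(\bar c\cdot\partial'),$$
where $w'=(w_1,\dots,w_n)$ and $\partial'=(\partial_1,\dots,\partial_n)$.

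For $z\in\mathbb B^n$ define
$$\Phi(z)=\frac{e^{\pi w_0(z\cdot w')}-1}{w_0}=\sum_{k\ge1}\frac{\pi^k}{k!}\,w_0^{k-1}(z\cdot w')^k .$$
Since $\|w_j^k\|^2=k!/\pi^k$, the $k$-th term has squared norm $\pi|z|^{2k}/k$. So $\Phi$ is a holomorphic map to $\mathcal S$, and $\|\Phi(z)\|^2=-\pi\log(1-|z|^2)$. Differentiating,
$$d\omega(X_c)\Phi(z)=\pi e^{\pi w_0(z\cdot w')}(\dot z\cdot w')-\pi c\cdot w'=d\Phi_z(\dot z)-\pi c\cdot w'.$$
The last term does not depend on $z$. Hence
$$\Phi(\gamma z)-\Phi(\gamma z')=\omega(\gamma)\big(\Phi(z)-\Phi(z')\big)$$
for $\gamma=\exp(sX_c)$. These elements generate $\mathrm{SU}(n,1)$. The identity also holds for the compact factors of $G_\infty$, which fix the ball and act by linear substitutions in variables absent from $\Phi$. Now take $b(\gamma)=\Phi(\gamma0)$. ∎

Let $N$ be divisible by $8$, and put $D=N/2$. Let $\mathcal H_N=\ell^2((\mathbb Z/D)^g)$, and define a surjection $\theta=\theta_N:\mathcal S\to\mathcal H_N$ by
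$$(\theta f)(r)=D^{-g/4}\sum_{k\equiv r\ (D)}f(k/\sqrt D).$$
Poisson summation gives
$$(\theta f,\theta f')=\sum_{l\in L}(\rho(\sqrt D\,l)f,f'). \tag{2}$$
In particular, for fixed $f,f'$ we have $(\theta_Nf,\theta_Nf')\to(f,f')$ as $N\to\infty$.

For $v=(p,q)\in L$ we have $\theta\rho(v/\sqrt D)=W_v\theta$, where
$$(W_v\psi)(r)=e^{\pi i p\cdot q/D+2\pi i q\cdot r/D}\psi(r+p).$$
As $v$ runs through representatives of $L/DL$, the $W_v$ form an orthogonal basis of $\operatorname{End}\mathcal H_N$. Each has squared Hilbert–Schmidt norm $D^g$.

The right side of (2) is invariant under $\omega(\Delta)$. So there is a unitary representation $U=U_N$ of $\Delta$ on $\mathcal H_N$ with $\theta\,\omega(\delta)=U(\delta)\,\theta$.

**Lemma 2.2.** *The representation $U_N$ is trivial on $\Delta(N)$.*

*Proof.* For $0\ne v\in L$, write $\rho(sv)=e^{2\pi i sQ_v}$ and put $A_v=e^{2\pi iDQ_v^2}$. After conjugation by a metaplectic operator, $Q_v$ is multiplication by $\xi_1$. In that model one checks that
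$$A_v\rho(u)A_v^{-1}=\rho(u-N\langle u,v\rangle v).$$

The function $(e^{2\pi is^2}-1)/(e^{2\pi is}-1)$ is smooth, and all its derivatives have polynomial growth. Hence a tempered distribution fixed by $\rho(\sqrt m\,v)$ is also fixed by $e^{2\pi i mQ_v^2}$. The coordinates of $\theta$ are fixed by $\rho(\sqrt D\,L)$, while $\Theta$ is fixed by $\rho(2L)$ and $4\mid D$. Thus every $A_v$ fixes both $\theta$ and $\Theta$.

Let $\delta\in\Delta(N)$. By (M) and Schur's lemma, $\omega(\delta)$ is a scalar times a product of operators $A_v^{\pm1}$. The scalar is $1$ because $\omega(\delta)$ fixes $\Theta$. So $\theta\,\omega(\delta)=\theta$. ∎

Consequently $U_N$ extends to $\overline\Delta$. The cocycle identity shows that
$$\beta_N=\theta_N\circ b:\Delta(N)\longrightarrow\mathcal H_N$$
is a homomorphism, and that
$$\beta_N(\delta\gamma\delta^{-1})=U_N(\delta)\beta_N(\gamma)\qquad(\delta\in\Delta,\ \gamma\in\Delta(N)). \tag{3}$$

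## 3. Decay of matrix coefficients

From now on, $|\cdot|$ applied to a vector or matrix denotes the largest absolute value of an entry.

For $y\in \mathrm{GL}_{2g}(\mathbb Z/N)$, define the *height* $\operatorname{ht}_N(y)$ to be the least $H$ such that
$$qy\equiv R\pmod N$$
for some integer $1\le q\le H$ and some integer matrix $R$ with $|R|\le H$. We do not require $q$ to be prime to $N$. Clearly $1\le\operatorname{ht}_N(y)\le N$.

**Proposition 3.1.** *For fixed $f,f'\in\mathcal S$ we have*
$$|(U_N(\delta)\theta_Nf,\theta_Nf')|\ll\operatorname{ht}_N(\delta)^{-1/(4g)},$$
*uniformly in $\delta\in\Delta$ and in $N$ divisible by $8$.*

*Proof.* Parseval's identity for the basis $(W_v)$, applied to two rank-one operators, gives
$$|(\psi,\psi')|^2=D^{-g}\sum_{v\in L/DL}(W_v\psi,\psi)\overline{(W_v\psi',\psi')}.$$
Take $\psi=\theta\omega(\delta)f$ and $\psi'=\theta f'$. Put $\varphi(v)=|(\rho(v)f,f)|$ and $\varphi'(v)=|(\rho(v)f',f')|$. By (2),
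$$|(\psi,\psi')|^2\le D^{-g}\sum_{(u,v)\in\Lambda}\varphi(u/\sqrt D)\,\varphi'(v/\sqrt D),$$
where $\Lambda=\{(u,v)\in L\oplus L:\ \delta u\equiv v \bmod D\}$.

Let $X$ be the set of points of $\Lambda$ of norm at most $\sqrt D/(4g)$. Taking differences shows that any cube of side $\sqrt D/(4g)$ contains at most $\#X$ points of $\Lambda$. Since $\varphi$ and $\varphi'$ decrease rapidly, we get $|(\psi,\psi')|^2\ll D^{-g}\,\#X$. It remains to prove
$$\#X\ll D^g\operatorname{ht}_N(\delta)^{-1/(2g)}. \tag{4}$$

Consider the symplectic form $\langle u,u'\rangle-\langle v,v'\rangle$ on $\mathbb R^{4g}$. Its values on $\Lambda$ are divisible by $D$, because $\delta$ is symplectic. Its values on $X$ have absolute value less than $D$, so they vanish. Thus $X$ spans an isotropic subspace $Y$, and $k=\dim Y\le2g$.

Let $1\le\mu_1\le\dots\le\mu_k\le\sqrt D$ be the successive minima of $\Lambda\cap Y$. The standard lattice point bound (see [He]) gives
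$$\#X\ll\prod_{i=1}^k\frac{\sqrt D}{\mu_i}.$$
If $k<2g$, then $\#X\ll D^{g-1/2}$, and (4) follows from $\operatorname{ht}_N(\delta)\le2D$.

Suppose $k=2g$, and put $\mu=\mu_{2g}$. Then $\#X\ll D^g/\mu$, so it suffices to show $\operatorname{ht}_N(\delta)\ll\mu^{2g}$. Choose $2g$ independent vectors $(u_i,v_i)\in\Lambda$ of norm at most $\mu$. Let $A$ and $B$ be the matrices with columns $u_i$ and $v_i$, so that $\delta A\equiv B\pmod D$.

If $\det A\ne0$, then
$$2\det(A)\,\delta\equiv2B\operatorname{adj}(A)\pmod N,$$
which gives the bound. If $\det A=0$, Cramer's rule gives a nontrivial integer relation among the $u_i$ with coefficients $O(\mu^{2g-1})$. This produces a nonzero vector $(0,v)\in\Lambda$ with $|v|\ll\mu^{2g}$. Since $v\in DL$, we get $\operatorname{ht}_N(\delta)\le2D\ll\mu^{2g}$. ∎

## 4. Levels with short periods

Let $\gamma_1,\dots,\gamma_k\in\mathrm{GL}_{2g}(\mathbb Z)$ be semisimple of infinite order. Loxodromic elements of $\Delta$ are examples. Let $t_i(N)$ be the order of $\gamma_i$ modulo $N$, and put $T(N)=\prod_it_i(N)$.

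**Proposition 4.1.** *There is a sequence of positive integers $(N_\nu)_{\nu\ge1}$ with the following properties.*

*(a) The number $\nu!$ divides $N_\nu$ and every $t_i(N_\nu)$.*

*(b) For every divisor $m$ of $N_\nu$, we have $T(N_\nu)/T(N_\nu/m)\le m^{1/\nu}$.*

*(c) For each $\varepsilon>0$ there is a constant $C_\varepsilon$ such that, for all $\nu$ and all $1\le X\le N_\nu$, some divisor $N'$ of $N_\nu$ satisfies $N'\ge X$ and $T(N')\le C_\varepsilon X^\varepsilon$.*

*Proof.* For an integer $y\ge2$, let $M_y$ be the largest integer such that $\gamma_i^{(y!)^3}\equiv1\pmod{M_y}$ for all $i$. Then $M_y\mid M_{y+1}$, every positive integer divides some $M_y$, and
$$\log T(M_y)\le3ky\log y. \tag{5}$$

Call an odd prime $p$ *good* if $\gamma_i^{p-1}\equiv1\pmod p$ for all $i$. Let $K$ be a Galois number field containing all the eigenvalues. By semisimplicity, all but finitely many primes that split completely in $K$ are good.

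*Step 1. For each $i$ and each prime power $\ell^e$, the good primes $p$ with $\ell^e\mid t_i(p)$ have positive lower density.*

Choose an eigenvalue $\lambda$ of $\gamma_i$ that is not a root of unity. It is a unit of $K$. Schinzel's theorem [Sc, Thm. 2] says that if $Z^m-\lambda$ has abelian Galois group over $K$, then $\lambda^w$ is an $m$-th power in $K$, where $w$ is the number of roots of unity in $K$. The unit group is finitely generated, so for some $j$ the Galois group of $Z^{\ell^j}-\lambda$ is non-abelian.

Put $K'=K(\zeta_{\ell^{j+e}})$. Then $K'(\lambda^{1/\ell^j})\ne K'$. By Chebotarev's theorem, a positive density of primes $p$ split completely in $K'$ but not in $K'(\lambda^{1/\ell^j})$. Discard finitely many of them. For the rest, $p$ is good, $\ell^{j+e}\mid p-1$, and some reduction of $\lambda$ in $\mathbb F_p$ is not an $\ell^j$-th power. The order of that reduction is divisible by $\ell^e$ and divides $t_i(p)$.

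*Step 2. If $\mathcal P$ is a set of good primes of positive lower density, there is $\eta>0$ such that at least $y^{1+\eta}$ primes of $\mathcal P$ divide $M_y$ for all large $y$.*

By Brun's sieve [HR], the number of primes $q\le Y$ with $mq+1$ prime is $O\big(mY/(\phi(m)\log^2Y)\big)$, uniformly in $m$. Fix $0<\eta<1/2$. For large $X$, the number of primes $p\le X$ such that $p-1$ has a prime factor greater than $X^{1-\eta}$ is therefore
$$\ll\sum_{m\le X^\eta}\frac{X}{\phi(m)\log^2X}\ll\frac{\eta X}{\log X},$$
with absolute implied constants.

Choose $\eta$ small in terms of the density of $\mathcal P$, and put $X=y^{1/(1-\eta)}\le y^2$. There remain $\gg X/\log X$ primes $p\in\mathcal P$ with $p\le X$ such that all prime factors of $p-1$ are at most $y$. For large $y$, this number exceeds $y^{1+\eta}$.

Let $p$ be one of these primes. Suppose $q$ is a prime factor of $p-1$, with $q^a\le y<q^{a+1}$. Since $p-1<q^{2a+2}$, the exponent of $q$ in $p-1$ is at most $2a+1\le3a$. Hence $p-1\mid(y!)^3$, and so $p\mid M_y$.

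*Step 3. Choice of the levels.*

Fix $\nu$. For each $y$, let $N=N(\nu,y)$ be a divisor of $M_y$ that maximizes $N/T(N)^\nu$. Comparing $N$ with $N/m$ gives the inequality in (b).

If $M\mid M_y$, compare $N$ with $\operatorname{lcm}(N,M)$ and use $T(\operatorname{lcm}(N,M))\le T(N)T(M)$. This gives
$$\gcd(N,M)\ge M/T(M)^\nu. \tag{6}$$
Taking $M=M_y$ and using (5), we see that $M_y/N$ has $O_\nu(y\log y)$ prime factors. By Steps 1 and 2, any prescribed integer therefore divides every $t_i(N)$ once $y$ is large.

It follows that any prescribed integer $M$ also divides $N$ once $y$ is large. Indeed, we eventually have $M\mid M_y$ and $t_i(M)\mid t_i(N)$ for all $i$. Then $T(\operatorname{lcm}(N,M))=T(N)$, and maximality forces $M\mid N$.

By Step 2 there are $\eta>0$ and $s_0$, independent of $\nu$, such that $\log M_s\ge s^{1+\eta}$ for $s\ge s_0$. Choose $s_\nu\ge s_0$ such that $3k\nu s\log s\le\frac12s^{1+\eta}$ for $s\ge s_\nu$. Now fix $y\geq s_\nu$ so large that $N_\nu:=N(\nu,y)$ satisfies (a) and is divisible by $M_{s_\nu}$. Then
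$$\log\gcd(N_\nu,M_s)\ge\tfrac12s^{1+\eta}\qquad(s_0\le s\le y). \tag{7}$$
For $s\le s_\nu$ this holds because $M_s\mid N_\nu$. For $s\geq s_\nu$ it follows from (5) and (6).

To prove (c), let $s\ge s_0$ be the least integer with $\frac12s^{1+\eta}\ge\log X$, and put $N'=\gcd(N_\nu,M_s)$. If $s\le y$, then $N'\ge X$ by (7). If $s>y$, then $N'=N_\nu\ge X$. In both cases $\log T(N')\le3ks\log s$. This bound is independent of $\nu$ and is $o(\log X)$ as $X\to\infty$. ∎

By (a) and (b), for each fixed $q\geq1$ and all large $\nu$,
$$q\mid N_\nu\qquad\text{and}\qquad t_i(N_\nu/q)=t_i(N_\nu)\ \text{ for all } i. \tag{8}$$

**Lemma 4.2.** *Let $\nu\ge64g$, $N=N_\nu$, $\gamma=\gamma_i$ and $t=t_i(N)$. Then*
$$\#\{j\in\mathbb Z/t:\ \operatorname{ht}_N(y\gamma^j)\le H\}\ll H^{1/(8g)},$$
*uniformly in $\nu$, $H\ge1$ and $y\in\mathrm{GL}_{2g}(\mathbb Z/N)$. The same holds with $\gamma^jy$ in place of $y\gamma^j$.*

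*Proof.* Put $\varepsilon=1/(32g)$. If $N<3H^2$, then (c) with $X=N$ gives $t\ll H^{2\varepsilon}$, which suffices. Otherwise (c) gives a divisor $N'\ge3H^2$ of $N$ with $t_i(N')\ll H^{2\varepsilon}$.

Suppose that $j$ and $j'$ are both counted and that $j\equiv j'\pmod{t_i(N')}$. Write
$$qy\gamma^j\equiv R,\qquad q'y\gamma^{j'}\equiv R'\pmod N,$$
with $q,q',|R|,|R'|\le H$. The matrix $q'R-qR'$ is divisible by $N'$ and has norm at most $2H^2$, so it is zero. Therefore $qq'(\gamma^j-\gamma^{j'})\equiv0\pmod N$.

Put $m=\gcd(qq',N)\le H^2$. Then $t_i(N/m)$ divides $j-j'$. By (b), the order of $j-j'$ in $\mathbb Z/t$ is at most $H^{2/\nu}$. A cyclic group has at most $B^2$ elements of order at most $B$. So each residue class modulo $t_i(N')$ contains at most $H^{4/\nu}$ counted values. The total is $\ll H^{2\varepsilon+4/\nu}\le H^{1/(8g)}$.

The argument for $\gamma^jy$ is identical. ∎

Write $\overline{\langle\gamma\rangle}=\{\gamma^a:a\in\widehat{\mathbb Z}\}$ for the closure of $\langle\gamma\rangle$ in $\overline\Delta$.

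**Lemma 4.3.** *If $\gamma\in\Delta$ is loxodromic, then $\overline{\langle\gamma\rangle}\cap\Delta=\langle\gamma\rangle$.*

*Proof.* By (a), the map $a\mapsto\gamma^a$ is injective on $\widehat{\mathbb Z}$. The centralizer of $\gamma$ in $\Delta$ acts properly on the axis of $\gamma$, so it contains $\langle\gamma\rangle$ with finite index. If $\gamma^a\in\Delta$, then $\gamma^{ma}=\gamma^s$ for some integers $m\ge1$ and $s$. Thus $ma=s$ in $\widehat{\mathbb Z}$, which forces $a\in\mathbb Z$. ∎

## 5. Asymptotic orthogonality of closed geodesics

Let $\gamma\in\Delta$ be loxodromic, of order $t$ modulo $N$. Define its *period vector* by
$$P_N(\gamma)=\beta_N(\gamma^t)=\sum_{j\in\mathbb Z/t}U_N(\gamma^j)\,\theta_Nb(\gamma).$$
It depends only on the class of $\gamma^t$ in $H_1(\Delta(N);\mathbb Q)$.

**Theorem 5.1.** *Fix finitely many loxodromic elements of $\Delta$, and let $N$ run through a sequence $(N_\nu)$ given for them by Proposition 4.1. Let $\gamma,\gamma'$ be among these elements, with orders $t,t'$ modulo $N$.*

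*(i) We have $\|P_N(\gamma)\|^2/t\to2\pi\tau(\gamma)>0$.*

*(ii) Let $x\in\overline\Delta$, and suppose that $(U_N(x)P_N(\gamma),P_N(\gamma'))/\sqrt{tt'}$ does not tend to $0$. Then there is an element*
$$\delta\in\Delta\cap\overline{\langle\gamma'\rangle}\,x\,\overline{\langle\gamma\rangle}$$
*such that a positive power of $\delta\gamma\delta^{-1}$ commutes with $\gamma'$.*

*Proof.* Fix $f,f'\in\mathcal S$. Combine Proposition 3.1 with Lemma 4.2 and sum over dyadic ranges of the height. For all $H\ge1$ we obtain
$$\sum_{\substack{j\in\mathbb Z/t\\ \operatorname{ht}_N(y\gamma^j)\ge H}}|(U(y\gamma^j)\theta f,\theta f')|\ll H^{-1/(8g)}, \tag{9}$$
uniformly in $y\in\overline\Delta$ and $\nu\geq64g$. The same estimate holds for the elements $\gamma'^{\,j}y$ with $j\in\mathbb Z/t'$. From now on, take $f=b(\gamma)$ and $f'=b(\gamma')$.

(i) By unitarity,
$$\frac{\|P_N(\gamma)\|^2}{t}=\sum_{j\in\mathbb Z/t}(U(\gamma^j)\theta f,\theta f).$$
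Fix $H\geq1$, and let $J(H)$ be the finite set of integers $j$ with $|\gamma^j|\le H$. We claim that for large $\nu$, reduction modulo $t$ is a bijection from $J(H)$ onto
$$\{j\in\mathbb Z/t:\operatorname{ht}_N(\gamma^j)\le H\}.$$

It is injective because $t\to\infty$. For surjectivity, consider the finitely many pairs $(q,R)$ with $q,|R|\le H$. We may ignore a pair unless $q\gamma^j\equiv R\pmod{N_\nu}$ is solvable for infinitely many $\nu$. For each remaining pair, compactness and (a) give $R=q\gamma^a$ for some $a\in\widehat{\mathbb Z}$. By (1) and Lemma 4.3, $R=q\gamma^{j_0}$ for an integer $j_0$, which lies in $J(H)$. The congruence now reads $\gamma^j\equiv\gamma^{j_0}\pmod{N/q}$. By (8), this means $j\equiv j_0\pmod t$ for large $\nu$. The claim follows.

For each fixed integer $j$, equation (2) shows that $(U(\gamma^j)\theta f,\theta f)$ tends to $c_j:=(\omega(\gamma^j)f,f)$. Estimate (9) with $H=1$ then gives $\sum_{j\in\mathbb Z}|c_j|<\infty$. By the claim and (9),
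$$\limsup_{\nu\to\infty}\Big|\frac{\|P_N(\gamma)\|^2}{t}-\sum_{j\in J(H)}c_j\Big|\ll H^{-1/(8g)}.$$
Letting $H\to\infty$, we get $\|P_N(\gamma)\|^2/t\to\sum_{j\in\mathbb Z}c_j$. Finally, Lemma 2.1 gives
$$\sum_{j\in\mathbb Z}c_j=\lim_{s\to\infty}\sum_{|j|<s}\Big(1-\frac{|j|}s\Big)c_j=\lim_{s\to\infty}\frac{\|b(\gamma^s)\|^2}{s}=2\pi\tau(\gamma).$$

(ii) We have
$$(U(x)P_N(\gamma),P_N(\gamma'))=\sum_{j\in\mathbb Z/t}\ \sum_{l\in\mathbb Z/t'}(U(\gamma'^{-l}x\gamma^j)\theta f,\theta f').$$
Apply (9) in either variable. The terms of height greater than $H$ contribute
$$O\big(\min(t,t')H^{-1/(8g)}\big)=O\big(\sqrt{tt'}\,H^{-1/(8g)}\big).$$
Each individual term is $O(1)$. Fix $H$ large enough. The hypothesis then yields $\varepsilon\in(0,1)$ and a single pair $(q,R)$ such that, for infinitely many $\nu$, the congruence
$$q\,\gamma'^{-l}x\gamma^j\equiv R\pmod N \tag{10}$$
has at least $\varepsilon\sqrt{tt'}$ solutions $(j,l)$.

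By compactness and (a), the matrix $\delta=R/q$ equals $\gamma'^{-a'}x\gamma^a$ for some $a,a'\in\widehat{\mathbb Z}$. By (1), $\delta\in\Delta$. After translating $(j,l)$ by $(a,a')$, congruence (10) becomes
$$(\delta\gamma\delta^{-1})^j\equiv\gamma'^{\,l}\pmod{N/q}.$$
By (8), for large $\nu$ the elements $\delta\gamma\delta^{-1}$ and $\gamma'$ have orders $t$ and $t'$ modulo $N/q$. So the number $s$ of solutions is the order of the intersection of the two cyclic groups they generate.

From $s\le t'$ and $s^2\ge\varepsilon^2tt'$ we get $t/s\le\varepsilon^{-2}$. Put $m=\lfloor\varepsilon^{-2}\rfloor!$. Then $\delta\gamma^m\delta^{-1}$ lies in the intersection, so it commutes with $\gamma'$ modulo $N_\nu/q$ for infinitely many $\nu$. Hence it commutes with $\gamma'$. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** The lattice $\Gamma$ commensurates the arithmetic subgroups of $G(F)$, so it lies in $G^{\mathrm{ad}}(F)$ [Bo]. Conjugation by $\Gamma$ therefore preserves the class of congruence subgroups. Intersecting finitely many conjugates, we may choose the group $\Delta$ of §2 to be normal and of finite index in $\Gamma$. In the same way, choose a decreasing sequence of congruence subgroups $\Delta_i\subset\Delta(i!)$, each normal in $\Gamma$.

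Let $\alpha\in\Gamma$ be loxodromic and let $\alpha'\in\Gamma$. Suppose that for every $i$ there is $x_i\in\Gamma$ with
$$x_i\alpha x_i^{-1}\equiv\alpha'\pmod{[\Delta_i,\Delta_i]}. \tag{11}$$
We show that $\alpha$ and $\alpha'$ are conjugate. After passing to a subsequence and replacing $\alpha'$ by a conjugate, we may assume that $x_i\in\Delta$ and that $x_i\to x\in\overline\Delta$.

Put $m=[\Gamma:\Delta]$, $\gamma=\alpha^m$ and $\gamma'=\alpha'^m$. These elements lie in $\Delta$, and $x\gamma x^{-1}=\gamma'$ in $\overline\Delta$. So $\gamma$ and $\gamma'$ have the same characteristic polynomial. Thus $\gamma'$ has an eigenvalue off the unit circle, and it is loxodromic. The two elements also have the same order $t$ modulo any given $N$.

Fix $N$ divisible by $8$. For large $i$, (11) shows that $x_i\gamma^tx_i^{-1}$ and $\gamma'^{\,t}$ agree modulo $[\Delta(N),\Delta(N)]$, and also $U_N(x_i)=U_N(x)$. By (3),
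$$P_N(\gamma')=U_N(x)P_N(\gamma).$$

Now let $N$ run through the levels given by Proposition 4.1 for $\gamma,\gamma'$. By Theorem 5.1(i),
$$\frac{(U_N(x)P_N(\gamma),P_N(\gamma'))}{t}=\frac{\|P_N(\gamma)\|^2}{t}\longrightarrow2\pi\tau(\gamma)\ne0.$$
By Theorem 5.1(ii), the set $\overline{\langle\gamma'\rangle}\,x\,\overline{\langle\gamma\rangle}=x\,\overline{\langle\gamma\rangle}$ contains an element $\delta\in\Delta$.

For each $i$ we thus have $\delta\equiv x_j\gamma^a\pmod{\Delta_i}$ for some $j\ge i$ and some integer $a$. Since $\gamma$ commutes with $\alpha$, (11) gives $\delta\alpha\delta^{-1}\equiv\alpha'\pmod{\Delta_i}$. As $\bigcap_i\Delta_i=1$, we conclude that $\delta\alpha\delta^{-1}=\alpha'$.

This proves the precise assertion of the theorem. The group $\Gamma/[\Delta_i,\Delta_i]$ is finitely generated and virtually abelian, hence conjugacy separable [For]. So $\alpha$ is conjugacy distinguished in $\Gamma$.

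Finally, in a torsion-free cocompact lattice every nontrivial element is loxodromic. The identity is conjugacy distinguished by residual finiteness. ∎

**Proof of Theorem B.** Choose positive powers $\gamma_i\in\Delta$ of the $\alpha_i$, and apply Theorem 5.1 to them with $x=1$.

Suppose the hypothesis of (ii) holds for $\gamma_i,\gamma_j$ with $i\ne j$. Then there are $\delta=\gamma_j^{a'}\gamma_i^a$, with $a,a'\in\widehat{\mathbb Z}$, and $r\ge1$ such that
$$\delta\gamma_i^r\delta^{-1}=\gamma_j^{a'}\gamma_i^r\gamma_j^{-a'}$$
commutes with $\gamma_j$. Hence $\gamma_i^r$ commutes with $\gamma_j$. This is impossible, since their axes are distinct.

The Gram matrix of the vectors $P_N(\gamma_i)/\sqrt{t_i(N)}$ therefore tends to the diagonal matrix with entries $2\pi\tau(\gamma_i)>0$. For large $N=N_\nu$, the vectors $\beta_N(\gamma_i^{t_i(N)})$ are linearly independent. Since $\beta_N$ is a homomorphism, the elements $\gamma_i^{t_i(N)}$ are linearly independent in $H_1(\Gamma\cap\Delta(N);\mathbb Q)$. Take $\Delta'=\Delta(N)$ and pass to a common exponent $m$. ∎

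**Proof of Corollary C.** If $\alpha$ has finite order, choose a torsion-free normal subgroup $\Gamma'$ of finite index. Then $\Gamma'\langle\alpha\rangle$ retracts onto $\langle\alpha\rangle$.

Otherwise $\alpha$ is loxodromic. By Theorem B there are a normal subgroup $\Gamma'$ of finite index and a homomorphism $\chi:\Gamma'\to\mathbb Z$ with $\chi(\alpha^r)\ne0$, where $r$ is the order of $\alpha$ in $\Gamma/\Gamma'$. Composing $\chi$ with the transfer gives a homomorphism $\chi':\Gamma'\langle\alpha\rangle\to\mathbb Z$ with $c:=\chi'(\alpha)=\chi(\alpha^r)\ne0$. The finite-index subgroup $\chi'^{-1}(c\mathbb Z)$ retracts onto $\langle\alpha\rangle$ by $\gamma\mapsto\alpha^{\chi'(\gamma)/c}$. ∎

## References

[Ag] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[AS] I. Agol, M. Stover, *Congruence RFRS towers*, arXiv:1912.10283.

[BHW] N. Bergeron, F. Haglund, D. Wise, *Hyperplane sections in arithmetic hyperbolic manifolds*, J. London Math. Soc. 83 (2011).

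[Bo] A. Borel, *Density and maximality of arithmetic subgroups*, J. reine angew. Math. 224 (1966).

[BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.

[CRZ] S. Chagas, Á. del Río, P. Zalesskii, *Arithmetic lattices of SO(1,n) and units of group rings*, arXiv preprint, 2023.

[DP] T. Delzant, P. Py, *Cubulable Kähler groups*, Geom. Topol. 23 (2019).

[Er] P. Erdős, *On the normal number of prime factors of p−1 and some related problems concerning Euler's φ-function*, Quart. J. Math. 6 (1935).

[FND] F. Faure, S. Nonnenmacher, S. De Bièvre, *Scarred eigenstates for quantum cat maps of minimal periods*, Comm. Math. Phys. 239 (2003).

[Fol] G. Folland, *Harmonic analysis in phase space*, Princeton Univ. Press, 1989.

[For] E. Formanek, *Conjugate separability in polycyclic groups*, J. Algebra 42 (1976).

[GR] S. Gelbart, J. Rogawski, *L-functions and Fourier–Jacobi coefficients for the unitary group U(3)*, Invent. Math. 105 (1991).

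[HR] H. Halberstam, H.-E. Richert, *Sieve methods*, Academic Press, 1974.

[He] M. Henk, *Successive minima and lattice points*, Rend. Circ. Mat. Palermo (2) Suppl. 70 (2002).

[Hi] R. Hill, *Residual finiteness and cuspidal cohomology of Picard modular surfaces*, arXiv:2609.07639.

[Ka] D. Kazhdan, *Some applications of the Weil representation*, J. Analyse Math. 32 (1977).

[LR] D. Long, A. Reid, *Subgroup separability and virtual retractions of groups*, Topology 47 (2008).

[Me] J. Mennicke, *Zur Theorie der Siegelschen Modulgruppe*, Math. Ann. 159 (1965).

[MZ] A. Minasyan, P. Zalesskii, *Virtually compact special hyperbolic groups are conjugacy separable*, Comment. Math. Helv. 91 (2016).

[Ro] D. Rohrlich, *Nonvanishing of L-functions for GL(2)*, Invent. Math. 97 (1989).

[Sc] A. Schinzel, *Abelian binomials, power residues and exponential congruences*, Acta Arith. 32 (1977).

[Sh] G. Shimura, *Automorphic forms and the periods of abelian varieties*, J. Math. Soc. Japan 31 (1979).

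[St] M. Stover, *Cohomological nonvanishing for algebraic fundamental groups of ball quotients*, arXiv:2508.20847.

[ST] M. Stover, D. Toledo, *Residual finiteness for central extensions of lattices in PU(n,1) and negatively curved projective varieties*, Pure Appl. Math. Q. 18 (2022).
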